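\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\raag}[1]{A_{#1}}
\newcommand{\bbg}[1]{BB_{#1}}
\newcommand{\flag}[1]{\Delta_{#1}}
\newcommand{\bb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

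\title[The isomorphism problem for BBGs]{The isomorphism problem for Bestvina--Brady groups and RAAG recognition in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Bestvina--Brady groups (BBGs) up to isomorphism. Two connected graphs define isomorphic BBGs if and only if they are related by a sequence of twists, where a twist is an elementary move performed along an edge. The groups need not be finitely presented, and the same classification holds for their pro-$p$ completions and their graded Lie algebras. As an application, we show that a finitely generated BBG is a right-angled Artin group (RAAG) if and only if its graph is dually chordal. The proof recovers the minimal separators and the maximal cliques of the graph from the Lie algebra, in the form of an arrangement of subspaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

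A finite simplicial graph $\Gamma$ determines the \emph{right-angled Artin group} (RAAG)
$$\raag\Gamma=\big\langle V(\Gamma)\ \big\vert\ [x,y] \text{ for all adjacent } x,y\big\rangle .$$
The \emph{Bestvina--Brady group} (BBG) $\bbg\Gamma$ is the kernel of the homomorphism $\raag\Gamma\to\zz$ with value $1$ on every vertex. It is finitely generated exactly when $\Gamma$ is connected, and finitely presented exactly when the flag complex $\flag\Gamma$ is simply connected \cite{BB97}.

A RAAG determines its graph \cite{Dro87}, but a BBG does not: all trees with $n$ edges give the free group of rank $n$. Every RAAG $\raag\Lambda$ is a BBG, namely that of the cone over $\Lambda$, while some finitely presented BBGs are not RAAGs \cite{PS07}. This leads to two questions, which are Problems 1.1 and 1.2 in \cite{CR26b}. The \emph{isomorphism problem} asks which graphs define isomorphic BBGs, and the \emph{RAAG recognition problem} asks which graphs define BBGs that are RAAGs. In this paper we answer both.

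Chang and Ruffoni solved the recognition problem in dimension two. They proved that if $\Gamma$ is biconnected and $\flag\Gamma$ is $2$-dimensional and simply connected, then $\bbg\Gamma$ is a RAAG if and only if $\Gamma$ has a tree $2$-spanner \cite[Theorem A]{CR26a}. In higher dimensions they found an obstruction, called a redundant triangle \cite[Theorem E]{CR26a}, and more recently a sufficient condition \cite[Theorem 1.6]{CR26b}. The latter is the existence of a \emph{tree clique-spanner}: a spanning tree $T$ such that, for every edge of $\Gamma$, the path in $T$ between its endpoints lies in a clique. The graphs that have such a tree are the \emph{dually chordal} graphs \cite{SB94}, and they can be recognized in linear time \cite{BDCV98}. We show that this condition is also necessary.

\begin{introtheorem}\label{thm:raag}
For a connected graph $\Gamma$, the following statements are equivalent.
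\begin{enumerate}
\item $\Gamma$ admits a tree clique-spanner, that is, $\Gamma$ is dually chordal.
\item $\Gamma$ is twist equivalent to a cone.
\item $\bbg\Gamma$ is a RAAG.
\item $\bbg\Gamma$ is an Artin group.
\item For some prime $p$, the pro-$p$ completion of $\bbg\Gamma$ is that of a RAAG.
\end{enumerate}
\end{introtheorem}

When $\dim\flag\Gamma\le2$, tree clique-spanners and tree $2$-spanners are the same thing, so we recover the criterion of \cite{CR26a}. Twist equivalence is defined next. It is the relation that solves the isomorphism problem, and we deduce Theorem~\ref{thm:raag} from that solution.

\subsection{The condition to be isomorphic: twists}\label{intro:twists}
Let $u$ and $w$ be adjacent vertices of $\Gamma$, and partition the other vertices into two sets $U$ and $W$. We call $\tau=(u,w,U,W)$ a \emph{twist} of $\Gamma$ if both endpoints of every edge from $U$ to $W$ are adjacent to both $u$ and $w$. The twisted graph $\Gamma^\tau$ is obtained by exchanging the roles of $u$ and $w$ for the vertices of $U$: for $x\in U$, an edge $xu$ becomes $xw$ and an edge $xw$ becomes $xu$. All other edges are kept; see Figure~\ref{fig:twist}. Two graphs are \emph{twist equivalent} if they are related by finitely many twists and graph isomorphisms.

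\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.7]
\foreach \s/\e in {0/1,7/-1}{
\begin{scope}[shift={(\s,0)}]
\draw[thick] (0,1.2)--(-1.2,0)--(0,-1.2)--(1.2,0)--(0,1.2);
\draw[thick] (-1.2,0)--(1.2,0);
\draw[very thick,red] (0,1.2)--(0,-1.2);
\draw[thick] (1.2,0)--(1.7,1.4)--(0,1.2);
\draw[thick] (-1.2,0)--(-1.7,1.4*\e)--(0,1.2*\e);
\fill (0,1.2) circle (0.1) node[above] {$u$};
\fill (0,-1.2) circle (0.1) node[below] {$w$};
\fill (-1.2,0) circle (0.1) node[left] {$x$};
\fill (1.2,0) circle (0.1) node[right] {$y$};
\fill (1.7,1.4) circle (0.1) node[right] {$b$};
\fill (-1.7,1.4*\e) circle (0.1) node[left] {$a$};
\end{scope}}
\end{tikzpicture}
\caption{A twist with $U=\{a,x\}$ and $W=\{b,y\}$. The graph on the left is a cone. The two cycle matroids are not isomorphic.}
\label{fig:twist}
\end{figure}

We write $\gr(G)$ for the graded Lie ring of the lower central series of a group $G$.

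\begin{introtheorem}\label{thm:iso}
For connected graphs $\Gamma$ and $\Gamma'$, the following statements are equivalent.
\begin{enumerate}
\item $\Gamma$ and $\Gamma'$ are twist equivalent.
\item $\bbg\Gamma\cong\bbg{\Gamma'}$.
\item For some prime $p$, the pro-$p$ completions of $\bbg\Gamma$ and $\bbg{\Gamma'}$ are isomorphic.
\item For some field $\kk$ of characteristic zero, the graded Lie algebras $\gr(\bbg\Gamma)\otimes\kk$ and $\gr(\bbg{\Gamma'})\otimes\kk$ are isomorphic.
\end{enumerate}
\end{introtheorem}

Twists do not change the vertex set, so one can decide from the graphs whether two BBGs are isomorphic. By (3), finitely generated BBGs are distinguished from each other by their finite quotients; for RAAGs this is due to Kropholler and Wilkes \cite{KW16}. Disconnected graphs are treated in Remark~\ref{rem:disconnected}.

A twist with no edges from $U$ to $W$ is a Whitney twist along the edge $uw$. Chang and Ruffoni showed that Whitney twists preserve finitely presented BBGs, and that they do not account for all isomorphisms \cite[Proposition 2.2 and Theorem 1.4]{CR26b}. Lei showed that a Whitney twist along two non-adjacent vertices can change the group; see \cite[Remark 2.3]{CR26b}. Theorem~\ref{thm:iso} identifies the move that was missing. It also gives an analogue of Droms' theorem for graphs that cannot be twisted.

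\begin{introcorollary}\label{cor:rigid}
Let $\Gamma$ be a connected graph with no $K_4$ subgraph and no separating pair of adjacent vertices. If $\bbg\Gamma\cong\bbg{\Gamma'}$, then $\Gamma\cong\Gamma'$.
\end{introcorollary}

\subsection{The invariants: separators and cliques}
A set $X$ of vertices defines a subspace $H_X$ of $H_1(\bbg\Gamma;\kk)$, spanned by the differences of its elements. The BNS-invariant and the resonance variety of a finitely presented BBG detect the subspaces $H_S$ for the separating sets $S$ that are minimal under inclusion \cite{PS07,CR26a}. Arrangements of this kind were used for RAAG recognition in \cite{KP14,DW18,CR26a}, and Lei \cite{Lei26} combined them with lower central series relations to study automorphisms of BBGs. We recover a larger arrangement. Here a minimal separator is a set that is minimal among those separating \emph{some given pair} of vertices.

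\begin{introtheorem}\label{thm:arrangement}
Let $\Gamma$ and $\Gamma'$ be biconnected graphs, and let $\kk$ have characteristic zero. If $\gr(\bbg\Gamma)\otimes\kk\cong\gr(\bbg{\Gamma'})\otimes\kk$ as graded Lie algebras, then there is an isomorphism that maps the subspaces $H_S$ of the minimal separators of $\Gamma$ onto those of $\Gamma'$, and the subspaces $H_K$ of the maximal cliques of $\Gamma$ onto those of $\Gamma'$.
\end{introtheorem}

Every isomorphism preserves the minimal separators, and we see this by counting twisted cocycles. The cliques are in general preserved only after a correction by automorphisms. To pass from subspaces back to graphs, we use the extension of Whitney's $2$-isomorphism theorem to hypergraphs by Vertigan and Whittle \cite{VW97}; our twists are modeled on their twisting operation. In the finitely presented case the cliques alone form a complete invariant, which takes the place of the cycle matroid considered in \cite{CR26b}.

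\begin{introcorollary}\label{cor:fp}
Let $\Gamma$ and $\Gamma'$ be biconnected graphs with simply connected flag complexes. Then $\bbg\Gamma\cong\bbg{\Gamma'}$ if and only if some linear isomorphism $H_1(\bbg\Gamma;\qq)\to H_1(\bbg{\Gamma'};\qq)$ maps the subspaces of the maximal cliques of $\Gamma$ onto those of $\Gamma'$.
\end{introcorollary}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} sets up notation. In \S\ref{sec:twists} we show that twists preserve BBGs. Theorem~\ref{thm:arrangement} is proved in \S\ref{sec:lie}. In \S\ref{sec:hyper} we derive the form of the Vertigan--Whittle theorem that we need from Whitney's theorem. Theorems~\ref{thm:raag} and~\ref{thm:iso} and the corollaries are proved in \S\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
Graphs are finite and simplicial. Unless we say otherwise, $\Gamma$ is connected, has at least two vertices, and has vertex set $V$. Primed symbols refer to a second graph $\Gamma'$. We identify a set of vertices with the full subgraph that it spans. For $X\subseteq V$, let $\lk(X)$ be the set of vertices outside $X$ with a neighbor in $X$, and put $\st(v)=\lk(v)\cup\{v\}$. A graph is \emph{biconnected} if it is connected, has at least three vertices, and has no cut vertex. A \emph{block} is a maximal connected subgraph without cut vertices, so it is either biconnected or a single edge, called a \emph{bridge}.

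Let $\kappa(S)$ be the number of components of $\Gamma\setminus S$. A component $C$ is \emph{full} if $\lk(C)=S$, and $S$ is a \emph{minimal separator} if $\Gamma\setminus S$ has at least two full components. Any two non-adjacent vertices lie in different full components of some minimal separator. One minimal separator may contain another. In a biconnected graph they all have at least two vertices.

Fix a field $\kk$ of characteristic zero. Let $\kk^X$ be the vector space with basis $X$, let $H_X\subseteq\kk^X$ be the subspace where the coordinates sum to zero, and put $H=H_V$. We have $H_X\cap H_Y=H_{X\cap Y}$. If $|X|\ge2$, then $H_X\subseteq H_Y$ if and only if $X\subseteq Y$. For $S\ne\varnothing$, forgetting the coordinates in $S$ identifies $H/H_S$ with $\kk^{V\setminus S}$. The dual $H^*$ is the space of functions $V\to\kk$ modulo constants, and $\one_X$ is the indicator function of $X$.

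A \emph{chain} from $x$ to $y$ is a sequence of sets in which consecutive sets meet, the first contains $x$, and the last contains $y$. For a family $\mathcal A$ of subsets of $V$ and a subset $E$, we have
\begin{equation}\label{eq:chain}
H_E\cap\sum_{F\in\mathcal A}H_F=\operatorname{span}\{x-y \mid x,y\in E\text{ are joined by a chain in }\mathcal A\}.
\end{equation}

\subsection{The Dicks--Leary presentation}
By \cite[Theorem 1]{DL99}, the group $\bbg\Gamma$ is generated by the elements $d_{xy}=xy^{-1}$, one for each oriented edge, with defining relations $d_{x_0x_1}^n\cdots d_{x_{l-1}x_l}^n=1$ for all closed edge paths $(x_0,\dots,x_l)$ and all $n\in\zz$. We use this in the following form.

\begin{lemma}\label{lem:DL}
Let $G$ be a group, and let $q_n\colon V\to G$, $n\in\zz$, be maps such that $q_n(x)q_n(y)^{-1}=(q_1(x)q_1(y)^{-1})^n$ for all $n$ and all adjacent $x,y$. Then $d_{xy}\mapsto q_1(x)q_1(y)^{-1}$ defines a homomorphism $\bbg\Gamma\to G$.
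\end{lemma}
\begin{proof}
The image of each relator telescopes.
\end{proof}

\subsection{The graded Lie algebra}
Let $L=L_\Gamma$ be the graded Lie algebra over $\kk$ generated by $V$ in degree one, with relations $[x,y]=0$ for adjacent $x,y$. Its degree two part has a basis consisting of one bracket $[x,y]$ for each pair of distinct non-adjacent vertices. Let
$$\bb=\bb_\Gamma=H\oplus L_2\oplus L_3\oplus\cdots$$
be the kernel of the map $L\to\kk$ with value $1$ on every vertex. Papadima and Suciu showed that $\gr(\bbg\Gamma)\otimes\kk=\bb$, with $d_{xy}$ corresponding to $x-y$ \cite[Proposition 4.2, Theorems 5.1 and 5.6]{PS07}. In particular, $\bb$ is generated by $H$. If $B\subseteq V$ is connected, then $L_B$ is a retract of $L$, so the subalgebra generated by $H_B$ is $\bb_B$. Isomorphisms of Lie algebras are always assumed to be graded.

\section{BBGs that are isomorphic}\label{sec:twists}

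\subsection{Twisting sets of vertices}
Let $\tau=(u,w,U,W)$, where $u\neq w$ and $V\setminus\{u,w\}=U\sqcup W$. For the moment $u$ and $w$ need not be adjacent. A set $E\subseteq V$ with $|E|\ge2$ is \emph{compatible} with $\tau$ if it contains $u$ and $w$ whenever it meets both $U$ and $W$. For such a set, let $E^\tau$ be the image of $E$ under the transposition $(u\,w)$ if $E$ meets $U$, and let $E^\tau=E$ otherwise. Let $\tau_*$ be the linear involution of $\kk^V$ that sends $x\in U$ to $u+w-x$ and fixes the other vertices. Then
\begin{equation}\label{eq:tau}
\tau_*(H_E)=H_{E^\tau}\qquad\text{for every compatible }E.
\end{equation}
Indeed, on $H_{U\cup\{u,w\}}$ the map $\tau_*$ is the negative of the transposition, on $H_{W\cup\{u,w\}}$ it is the identity, and it preserves $H_E$ when $u,w\in E$.

\begin{lemma}\label{lem:cliques twist}
Suppose that $u$ and $w$ are adjacent. Then $\tau$ is a twist of $\Gamma$ if and only if all maximal cliques are compatible with $\tau$. In this case the maximal cliques of $\Gamma^\tau$ are the sets $K^\tau$, where $K$ is a maximal clique of $\Gamma$.
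\end{lemma}
\begin{proof}
Let $\tau$ be a twist, and let $K$ be a maximal clique meeting $U$ and $W$. Every vertex of $K\setminus\{u,w\}$ lies on an edge from $U$ to $W$, so it is adjacent to $u$ and $w$. Hence $u,w\in K$. The converse holds because every edge lies in a maximal clique.

Now $\tau$ is also a twist of $\Gamma^\tau$, so the maximal cliques of both graphs are compatible. A compatible set $E$ is a clique of $\Gamma$ if and only if $E^\tau$ is a clique of $\Gamma^\tau$, and $E\mapsto E^\tau$ preserves inclusions by \eqref{eq:tau}.
\end{proof}

\subsection{Twists preserve BBGs}

\begin{proposition}\label{prop:twist}
If $\tau$ is a twist of $\Gamma$, then there is an isomorphism $\bbg\Gamma\to\bbg{\Gamma^\tau}$ that induces $\tau_*$ on $H$.
\end{proposition}
\begin{proof}
The graph $\Gamma^\tau$ is connected. Define $q_n\colon V\to\raag{\Gamma^\tau}$ by $q_n(x)=x^{-n}u^nw^n$ for $x\in U$ and $q_n(x)=x^n$ otherwise. Let $xy$ be an edge of $\Gamma$ with $x\in U$. Then $q_n(x)q_n(y)^{-1}$ equals
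$$x^{-n}y^n,\qquad x^{-n}w^n,\qquad x^{-n}u^n,\qquad\text{or}\qquad x^{-n}u^nw^ny^{-n},$$
according as $y\in U$, $y=u$, $y=w$, or $y\in W$. In each case the letters that appear span a clique of $\Gamma^\tau$. So Lemma~\ref{lem:DL} applies, and gives a homomorphism $\bbg\Gamma\to\bbg{\Gamma^\tau}$ that induces $\tau_*$.

This homomorphism is the identity on the generators $d_{xy}$ with $x,y\in W\cup\{u,w\}$. On those with $x,y\in U\cup\{u,w\}$, it applies the transposition $(u\,w)$ and inverts. These two kinds of elements generate $\bbg\Gamma$, since $d_{xy}=d_{xu}d_{uy}$ for an edge from $U$ to $W$. Hence the same construction for $\Gamma^\tau$ gives the inverse.
\end{proof}

\begin{lemma}\label{lem:wedge}
If there is a bijection between the blocks of $\Gamma$ and those of $\Gamma'$ under which corresponding blocks are twist equivalent, then $\Gamma$ and $\Gamma'$ are twist equivalent.
\end{lemma}
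\begin{proof}
Let $\Gamma$ be the union of connected graphs $\Gamma_1$ and $\Gamma_2$ with a single common vertex $u$. If $w$ is a neighbor of $u$ in $\Gamma_1$, then the twist with $U=V(\Gamma_2)\setminus\{u\}$ reattaches $\Gamma_2$ at $w$. So the twist class of $\Gamma$ does not depend on the gluing vertex in $\Gamma_1$, nor, by symmetry, on the one in $\Gamma_2$. A twist $(u,w,U,W)$ of $\Gamma_1$ extends to $\Gamma$: attach $\Gamma_2$ at $u$ and add its other vertices to $W$. Thus the twist class of $\Gamma$ depends only on those of $\Gamma_1$ and $\Gamma_2$. By induction, every connected graph is twist equivalent to the wedge of its blocks at one common vertex, and the class of this wedge depends only on the classes of the blocks.
\end{proof}

\section{The Lie algebra of a BBG and its defining graph}\label{sec:lie}

\subsection{Twisted cocycles}
Let $\varphi\in H^*$, extended by zero to the higher degrees of $\bb$. Let $Z(\varphi)\subseteq H^*$ be the space of restrictions to $H$ of the linear maps $\zeta\colon\bb\to\kk$ such that
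$$\zeta([a,b])=\varphi(a)\zeta(b)-\varphi(b)\zeta(a)\qquad\text{for all }a,b\in\bb.$$
The condition says that $\rho(a)=\left(\begin{smallmatrix}\varphi(a)&\zeta(a)\\0&0\end{smallmatrix}\right)$ is a representation of $\bb$. The assignment $\varphi\mapsto Z(\varphi)$ depends only on the graded Lie algebra $\bb$. It is an analogue of the resonance varieties of \cite{PS07} that takes the relations of all degrees into account.

\begin{lemma}\label{lem:cocycles}
Let $\varphi\colon V\to\kk$ be non-constant, with values $c_1,\dots,c_r$ and level sets $X_1,\dots,X_r$. Let $Z_0(\varphi)\subseteq H^*$ be the span of the functions $(\varphi-c_i)\one_C$, where $1\le i\le r$ and $C$ is a component of $\Gamma\setminus X_i$.
\begin{enumerate}
\item $Z_0(\varphi)\subseteq Z(\varphi)$, and $\dim Z_0(\varphi)\le1+\sum_i(\kappa(X_i)-1)$.
\item If $\psi\in Z(\varphi)$ is constant on each $X_i$, then $\psi\in Z_0(\varphi)$.
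\end{enumerate}
\end{lemma}
\begin{proof}
Proof of (1). Send a vertex $x$ to $(\varphi(x)-c_i)\left(\begin{smallmatrix}1&\one_C(x)\\0&0\end{smallmatrix}\right)$. The images of adjacent vertices are linearly dependent, so this defines a representation of $L$. Its restriction to $\bb$ shows that $(\varphi-c_i)\one_C\in Z(\varphi)$. For fixed $i$ these functions add up to $\varphi$ in $H^*$, which gives the bound.

Proof of (2). For an edge $xy$, let $\sigma(xy)=\frac{\psi(y)-\psi(x)}{\varphi(y)-\varphi(x)}$ if $\varphi(x)\ne\varphi(y)$, and let $\sigma(xy)=0$ otherwise. If $\rho$ is the representation associated with $\psi$, then in both cases
$$\exp\big(t\rho(y-x)\big)=\begin{pmatrix}e^{at}&\sigma(xy)(e^{at}-1)\\0&1\end{pmatrix},\qquad a=\varphi(y)-\varphi(x),$$
as formal power series in $t$. Let $(x_0,\dots,x_l)$ be a closed edge path. Adjacent vertices commute, so the product $\prod_j\exp(t(x_j-x_{j-1}))$ telescopes to $1$ in $\mathcal U(L)[[t]]$, where $\mathcal U$ denotes the enveloping algebra. Since $\mathcal U(\bb)\subseteq\mathcal U(L)$, we may apply $\rho$ to this identity. The upper right entry, multiplied by $e^{\varphi(x_0)t}$, gives
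$$\sum_j\sigma(x_{j-1}x_j)\big(e^{\varphi(x_j)t}-e^{\varphi(x_{j-1})t}\big)=0.$$
The series $e^{c_it}$ are linearly independent, so the coefficient of each one vanishes. As this holds for all closed paths, there are functions $s_i\colon V\to\kk$ with
$$s_i(y)-s_i(x)=\sigma(xy)\big(\one_{X_i}(y)-\one_{X_i}(x)\big)\qquad\text{for every edge }xy.$$
Each $s_i$ is constant on the components of $\Gamma\setminus X_i$. The sum $\sum_is_i$ is constant, and we may assume that it is zero. The function $\theta=\sum_i(c_i-\varphi)s_i=\sum_ic_is_i$ lies in $Z_0(\varphi)$, and along every edge it satisfies
$$\theta(y)-\theta(x)=\sigma(xy)(\varphi(y)-\varphi(x))=\psi(y)-\psi(x).$$
Hence $\psi=\theta$ in $H^*$.
\end{proof}

For a subspace $P\subsetneq H$ with annihilator $P^\perp\subseteq H^*$, and for $\varphi\in P^\perp$, put $Z_P(\varphi)=Z(\varphi)\cap P^\perp$. A statement holds for \emph{generic} $\varphi\in P^\perp$ if it holds on a non-empty Zariski open set. For generic $\varphi\in P^\perp$, we have $\varphi(x)=\varphi(y)$ only if $x-y\in P$. Then all elements of $P^\perp$ are constant on the level sets of $\varphi$, so
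\begin{equation}\label{eq:generic}
Z_P(\varphi)=Z_0(\varphi)\cap P^\perp\qquad\text{for generic }\varphi\in P^\perp.
\end{equation}

\subsection{Recovering the blocks}

\begin{lemma}\label{lem:summands}
Suppose that $H/P=E_1\oplus\dots\oplus E_m$, and write $\varphi=\varphi_1+\dots+\varphi_m$ for the corresponding decomposition of $\varphi\in P^\perp$. Suppose that $Z_P(\varphi)$ is spanned by $\varphi_1,\dots,\varphi_m$ for generic $\varphi$. Then the summands $E_j$ of dimension at least two are determined by $\bb$ and $P$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of $\omega\in\bigwedge^2(H/P)$ such that, for generic $\varphi$, we have $(\varphi\wedge\psi)(\omega)=0$ for all $\psi\in Z_P(\varphi)$. The identities $(\varphi\wedge\varphi_j)(\omega)=0$ are polynomial in $\varphi$, so they then hold for all $\varphi$. Hence $\Omega=\bigoplus_j\bigwedge^2E_j$. The rank of an element of $\Omega$ is the sum of the ranks of its components, so $0\ne a\wedge b\in\Omega$ forces $a$ and $b$ into the same $E_j$. Thus the summands in question are the maximal subspaces $E$ with $\dim E\ge2$ and $\bigwedge^2E\subseteq\Omega$.
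\end{proof}

The next statement is a Lie algebra version of the Grushko decomposition of $\bbg\Gamma$, for which see \cite[\S1.3]{Lei26}.

\begin{proposition}\label{prop:blocks}
If $\bb_\Gamma\cong\bb_{\Gamma'}$, then $\Gamma$ and $\Gamma'$ have the same number of bridges, and there is a bijection $B\mapsto B'$ between their biconnected blocks such that $\bb_B\cong\bb_{B'}$.
\end{proposition}
\begin{proof}
Take $P=0$ and $H=\bigoplus_BH_B$, where $B$ ranges over the blocks. A generic $\varphi$ is injective on $V$, and by \eqref{eq:generic} the space $Z(\varphi)$ is spanned by the functions $(\varphi-\varphi(x))\one_C$, where $C$ is a component of $\Gamma\setminus\{x\}$. Such a function is the sum of the $\varphi_B$ with $B\subseteq C\cup\{x\}$. Conversely, $\varphi_B$ is $\varphi$ minus the sum of those functions with $x\in B$ and $C\cap B=\varnothing$. By Lemma~\ref{lem:summands}, an isomorphism matches the subspaces $H_B$ of the biconnected blocks, and hence the subalgebras that they generate. The number of bridges is then determined by $\dim H$.
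\end{proof}

\subsection{Recovering the minimal separators}
For $S\subsetneq V$, let $\mu(S)$ be one less than the number of full components of $\Gamma\setminus S$, or zero if there are none. So $\mu(S)>0$ exactly when $S$ is a minimal separator.

\begin{lemma}\label{lem:count}
For every $X\subsetneq V$ we have $\kappa(X)-1\le\sum_{S\subseteq X}\mu(S)$. If $X$ is a minimal separator, then equality holds, and $\lk(C)$ is a minimal separator for every component $C$ of $\Gamma\setminus X$.
\end{lemma}
\begin{proof}
For each $S$, mark $\mu(S)$ of the full components of $\Gamma\setminus S$. We claim that the locally constant functions on $\Gamma\setminus X$ are spanned by $1$ and the restrictions of the $\one_D$, where $D$ is a marked component of some $S\subseteq X$. This implies the inequality. We use induction on $|X|$. A component $C$ of $\Gamma\setminus X$ that is not full is also a component of $\Gamma\setminus\lk(C)$, and $\lk(C)\subsetneq X$. So $\one_C$ is in the span. At most one full component is unmarked, and its indicator function is $1$ minus those of all other components. This proves the claim.

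Now let $X$ be a minimal separator and $S\subsetneq X$. The set $X\setminus S$ and the full components of $\Gamma\setminus X$ lie in a single component of $\Gamma\setminus S$, which is full. The other components of $\Gamma\setminus S$ are the components $C$ of $\Gamma\setminus X$ with $\lk(C)\subseteq S$. So $\mu(S)$ is the number of components $C$ of $\Gamma\setminus X$ with $\lk(C)=S$. Both assertions follow.
\end{proof}

For the rest of \S\ref{sec:lie}, the graphs $\Gamma$ and $\Gamma'$ are biconnected and $f\colon\bb_\Gamma\to\bb_{\Gamma'}$ is an isomorphism.

\begin{proposition}\label{prop:separators}
There is a bijection $S\mapsto S'$ between the minimal separators of $\Gamma$ and $\Gamma'$ such that $f(H_S)=H_{S'}$. For each $S$, there is a bijection $C\mapsto C'$ between the components of $\Gamma\setminus S$ and of $\Gamma'\setminus S'$ with at least two vertices such that $f(H_{S\cup C})=H_{S'\cup C'}$.
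\end{proposition}
\begin{proof}
Let $S$ be a minimal separator. A generic $\varphi\in H_S^\perp$ is represented by a function that vanishes on $S$ and takes distinct non-zero values elsewhere. There are no cut vertices, so \eqref{eq:generic} gives
\begin{equation}\label{eq:ZS}
Z_{H_S}(\varphi)=\operatorname{span}\{\varphi\one_C\mid C\text{ is a component of }\Gamma\setminus S\}.
\end{equation}
This space has dimension $\kappa(S)$.

For a subspace $P\subseteq H$, put $\mu(P)=\mu(S)$ if $P=H_S$ for a minimal separator $S$, and $\mu(P)=0$ otherwise. We prove that $\mu(P)=\mu'(fP)$ by induction on $\dim P$. Suppose that $P=H_S$ for a minimal separator $S$. Choose $\varphi\in P^\perp$ such that both $\varphi$ and $\varphi'=\varphi\circ f^{-1}\in(fP)^\perp$ are generic. Each level set $X'$ of $\varphi'$ satisfies $H_{X'}\subseteq fP$. By \eqref{eq:generic}, \eqref{eq:ZS} and Lemmas~\ref{lem:cocycles} and~\ref{lem:count},
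\begin{align*}
\sum_{Q\subseteq P}\mu(Q)&=\kappa(S)-1=\dim Z_P(\varphi)-1=\dim Z_{fP}(\varphi')-1\\
&\le\sum_{X'}(\kappa'(X')-1)\le\sum_{Q\subseteq P}\mu'(fQ),
\end{align*}
where $Q$ ranges over subspaces. The terms with $Q\ne P$ cancel by induction. So $\mu(P)\le\mu'(fP)$ whenever $\mu(P)>0$. Together with the same statement for $f^{-1}$, this gives $\mu(P)=\mu'(fP)$, and the first assertion follows.

The second assertion follows from \eqref{eq:ZS} and Lemma~\ref{lem:summands}, applied to the decomposition $H/H_S=\bigoplus_C\kk^C$.
\end{proof}

\subsection{Recovering the cliques}
Components with a single vertex need not be preserved by $f$, because of the transvections of $L$. We now remove this ambiguity. For a minimal separator $S$, put
\begin{gather*}
Y(S)=\{x\in V\mid S\subseteq\st(x)\},\qquad R(S)=Y(S)\setminus S,\\
F(S)=\{v\in V\mid\lk(v)=S\}\subseteq R(S).
\end{gather*}

\begin{lemma}\label{lem:R}
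We have $f(H_{S\cup R(S)})=H_{S'\cup R(S')}$.
\end{lemma}
\begin{proof}
Consider the pairs $(Q,D)$, where $Q$ is a minimal separator, $D$ is a component of $\Gamma\setminus Q$ with $|D|\ge2$, $S\subseteq Q\cup D$, and $S\not\subseteq Q$. By Proposition~\ref{prop:separators}, the map $f$ matches these pairs with the analogous pairs for $S'$. So it suffices to show that $S\cup R(S)$ is the intersection of the sets $Q\cup D$, where an empty intersection means $V$.

For such a pair $S$ meets $D$, so every vertex of $R(S)$ lies in $D\cup\lk(D)\subseteq Q\cup D$. Conversely, let $x\notin S\cup R(S)$. Choose $s\in S$ not adjacent to $x$, and a full component $C$ of $\Gamma\setminus S$ not containing $x$. The connected set $C\cup\{s\}$ lies in a component $D$ of $\Gamma\setminus\st(x)$. The set $Q=\lk(D)\subseteq\lk(x)$ is a minimal separator, since both $D$ and the component of $x$ are full. We have $S=\lk(C)\subseteq Q\cup D$, $s\in D$, $|D|\geq 2$, and $x\notin Q\cup D$.
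\end{proof}

\begin{lemma}\label{lem:centralizer}
The centralizer of $H_S$ in $H$ and its subspace $H_{Y(S)}$ have the same image $A(S)$ in $H/H_S$. This image is $\kk^{R(S)}$ if $Y(S)$ meets $S$, and it is $H_{R(S)}$ otherwise.
\end{lemma}
\begin{proof}
The subspace $H_{Y(S)}$ centralizes $H_S$ and has the stated image. Let $y=\sum y_xx\in H$ centralize $H_S$. For $x\notin S\cup R(S)$, choose $s\in S$ not adjacent to $x$ and $s_1\in S\setminus\{s\}$. The coefficient of $[x,s]$ in $[y,s-s_1]$ is $y_x$, so $y_x=0$. Hence the image of $y$ is in $\kk^{R(S)}$.

Suppose that $Y(S)\cap S=\varnothing$, so that each $s\in S$ has a non-neighbor $s_1\in S\setminus\{s\}$. If $S$ has a third vertex $s_2$, then the coefficient of $[s,s_1]$ in $[y,s_1-s_2]$ is $y_s$. If $S=\{s,s_1\}$, then the coefficient of $[s,s_1]$ in $[y,s_1-s]$ is $y_s+y_{s_1}$. In both cases $\sum_{s\in S}y_s=0$, so the image of $y$ is in $H_{R(S)}$.
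\end{proof}

\begin{lemma}\label{lem:correction}
We can choose $f$ so that, for every minimal separator $S$, it maps the family $\{H_{\st(v)}\mid v\in F(S)\}$ onto the family $\{H_{\st(v')}\mid v'\in F(S')\}$.
\end{lemma}
\begin{proof}
Fix $S$, write $Y,R,F$ and $Y',R',F'$ for the sets associated with $S$ and $S'$, and let $\bar f\colon\kk^{V\setminus S}\to\kk^{V'\setminus S'}$ be induced by $f$. Lemma~\ref{lem:R} gives $\bar f(\kk^R)=\kk^{R'}$. The set $R\setminus F$ consists of the vertices of $R$ in components with at least two vertices, so $\bar f(\kk^{R\setminus F})=\kk^{R'\setminus F'}$ by Proposition~\ref{prop:separators}. In particular $|F|=|F'|$. We may assume $F\ne\varnothing$, and we choose a bijection $v\mapsto v'$ from $F$ to $F'$.

By Lemma~\ref{lem:centralizer} we have $\bar f(A(S))=A(S')$, so $S$ and $S'$ fall into the same case of that lemma. In the first case put $\lambda=1$. In the second case the vectors $\bar f^{-1}(v')$ all have the same non-zero coordinate sum, and we let $\lambda$ be its inverse. In both cases $\lambda\bar f^{-1}(v')-v\in A(S)$, so this vector is the image of some $a_v\in H_Y$. Define
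$$g(v)=v+a_v\quad(v\in F),\qquad g(x)=x\quad(x\notin F).$$
The neighbors of a vertex of $F$ lie in $S$. They are fixed by $g$ and commute with $\kk^Y$, so $g$ extends to an endomorphism of $L$. The vectors $\bar f^{-1}(v')$ form a basis of $\kk^R/\kk^{R\setminus F}$, so $g$ is invertible in degree one. It is therefore surjective, and hence bijective, in every degree. It preserves coordinate sums, so it restricts to an automorphism of $\bb$. By construction $fg(H_{S\cup\{v\}})=H_{S'\cup\{v'\}}$ for all $v\in F$, which is the required property for $S$.

It remains to check that this does not disturb the other separators, so that they can be treated one at a time. The map $g$ preserves $H_X$ whenever $X\cap F=\varnothing$ or $Y\subseteq X$. Let $S_1\ne S$ be a minimal separator. If $S_1$ contains some $v\in F$, then $v$ has neighbors $a,b\in S$ in two different full components of $\Gamma\setminus S_1$, and $Y\subseteq\st(a)\cap\st(b)\subseteq S_1$. Next let $v_1\in F(S_1)$, so that $v_1\notin F$. If $\st(v_1)$ meets $F$, then $v_1\in S$ and $Y\subseteq\st(v_1)$. Thus $g$ preserves both $H_{S_1}$ and $H_{\st(v_1)}$.
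\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arrangement}]
Choose $f$ as in Lemma~\ref{lem:correction}. It matches the minimal separators by Proposition~\ref{prop:separators}. We claim that for every minimal separator $S$ and every component $C$ of $\Gamma\setminus S$, there is a component $C'$ of $\Gamma'\setminus S'$ with $f(H_{S\cup C})=H_{S'\cup C'}$. Only the case $C=\{v\}$ is new. By Lemma~\ref{lem:count}, the set $S_0=\lk(v)\subseteq S$ is a minimal separator. So $f$ maps $H_{S\cup\{v\}}=H_S+H_{\st(v)}$ to $H_{S'}+H_{\st(v')}$ for a vertex $v'$ with $\lk(v')=S_0'\subseteq S'$. Comparing dimensions gives $v'\notin S'$, so $\{v'\}$ is a component of $\Gamma'\setminus S'$.

A set $K$ is a clique if and only if, for every minimal separator $S$, it is contained in $S\cup C_S$ for some component $C_S$ of $\Gamma\setminus S$. If $K$ is a clique of $\Gamma$, it follows that $K'=\bigcap_S(S'\cup C_S')$ is a clique of $\Gamma'$ with $f(H_K)\subseteq H_{K'}$. The same holds for $f^{-1}$. Hence $f$ matches the subspaces of the maximal cliques.
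\end{proof}

\section{Twists of hypergraphs}\label{sec:hyper}

A \emph{hypergraph} is a finite set $V$ with an indexed family $(E_i)_{i\in I}$ of subsets, each with at least two elements. A \emph{twist} of it is a quadruple $\tau=(u,w,U,W)$, as in \S\ref{sec:twists}, with which every $E_i$ is compatible. The twisted hypergraph is $(E_i^\tau)_{i\in I}$.

Vertigan and Whittle \cite{VW97} characterized the hypergraphs that have the same polymatroid. The following proposition is a linear form of their theorem. We include a proof, which reduces it to Whitney's theorem \cite{Whi33,Wag85}: a bijection between the edges of two biconnected graphs that preserves cycles is induced by a graph isomorphism after a sequence of Whitney twists. In our language, a Whitney twist is a twist of the hypergraph of edges.

\begin{proposition}\label{prop:VW}
Let $(E_i)_{i\in I}$ and $(E_i')_{i\in I}$ be hypergraphs on $V$ and $V'$. Suppose that a linear isomorphism $f\colon H_V\to H_{V'}$ satisfies $f(H_{E_i})=H_{E_i'}$ for all $i$. Then, after a sequence of twists, there is a bijection $V\to V'$ that sends $E_i$ to $E_i'$ for all $i$.
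\end{proposition}
\begin{proof}
Call $E\subseteq V$ \emph{matched} if $|E|\ge2$ and $f(H_E)=H_{E'}$ for some $E'\subseteq V'$. The sets $E_i$ and $V$ are matched. If two matched sets share at least two elements, then their union and intersection are matched.

By \eqref{eq:tau}, we may twist either hypergraph and replace $f$ by any isomorphism that satisfies the hypothesis. Do this so that the number of matched sets is as large as possible. Then no new matched set can be created by a twist compatible with all matched sets, or by an automorphism of $H$ preserving all their subspaces.

Let $G$ be the graph on $V$ whose edges are the matched pairs, and let $G'$ be the corresponding graph on $V'$. Cycles are the minimal linearly dependent sets of edges, so the bijection between the edges of $G$ and $G'$ preserves cycles. A matched set $E$ is connected in $G$ if and only if its edges span $H_E$, and so if and only if $E'$ is connected in $G'$.

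\smallskip
\emph{Step 1: every matched set is connected in $G$.}
Otherwise, let $E$ be a minimal disconnected matched set, with components $X_1,\dots,X_m$. Let $N=\bigoplus_jH_{X_j}$ be the span of its edges. Call a matched set \emph{small} if it does not contain $E$. By minimality, a small set meets at most one $X_j$. The same holds in $V'$. Pick $x_1\in X_1$ and $x_2\in X_2$. We will make the pair $\{x_1,x_2\}$ matched, which is a contradiction.

Suppose first that no chain of small sets joins two different components. Let $\theta\in H^*$ be the indicator function of the set formed by $X_1$ and the vertices joined to it by such chains. It vanishes on $H_F$ for small $F$, and $\theta(x_1-x_2)=1$. Choose $x',y'\in E'$ such that $r=f^{-1}(x'-y')$ has $\theta(r)\ne0$. The map $g(h)=h+\theta(h)(r-x_1+x_2)$ has determinant $\theta(r)$ and preserves $H_F$ for all matched $F$. Moreover $fg(x_1-x_2)=x'-y'$, as desired.

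Suppose now that such a chain exists. Let $\mathcal A$ be any minimal family of small sets with $H_E\cap\sum_{F\in\mathcal A}H_F\not\subseteq N$. By \eqref{eq:chain}, it is a chain $F_1,\dots,F_l$ joining two components, and only $F_1$ and $F_l$ meet $E$. So the intersection is $H_{E_0}$, where $E_0=(F_1\cup F_l)\cap E$. The same description applies in $V'$, so $E_0$ is matched. It is disconnected, and therefore $E_0=E$. It follows that $m=2$, and that for $j=1,2$ every chain of matched sets from $X_1$ to $X_2$ has a member that contains $X_j$.

Let $\theta_j$ be the indicator function of the set formed by $X_1$ and the vertices joined to it by chains of matched sets not containing $X_j$. It equals $1$ on $X_1$ and $0$ on $X_2$, and it vanishes on $H_F$ for matched $F\not\supseteq X_j$. Take $x'$ and $y'$ in different components of $E'$, and write
$$f^{-1}(x'-y')=\lambda(x_1-x_2+h_1+h_2),\qquad\lambda\ne0,\quad h_j\in H_{X_j}.$$
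The map $g(h)=h+\theta_1(h)h_1+\theta_2(h)h_2$ is unipotent and preserves $H_F$ for all matched $F$. Moreover $fg(x_1-x_2)=\lambda^{-1}(x'-y')$, as desired.

\smallskip
\emph{Step 2: sliding blocks.}
By Step 1, the graphs $G$ and $G'$ are connected. Their blocks correspond to each other and are matched. Say that a matched set \emph{uses} a block if it contains an edge of that block; this means the same in $G$ and in $G'$. The union of the blocks used by a matched set is connected in both graphs, so it is matched. Recall that a connected union of blocks meets any other block in at most one vertex. Also, a connected set that uses two blocks uses all blocks between them and contains the cut vertices between them.

Let $B$ and $C$ be blocks of $G$ that meet at a vertex $u$. Let $\mathcal K$ be the smallest set of blocks that contains $C$ and has the following property: a matched set that uses a block of $\mathcal K$ but does not use $B$ uses only blocks of $\mathcal K$. The union $K$ of these blocks is matched and meets $B$ only in $u$. Let $\mathcal F$ be the family of matched sets that use both $B$ and a block of $\mathcal K$, and put $X=B\cap\bigcap_{F\in\mathcal F}F$. Then $u\in X$.

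Let $w\in X\setminus\{u\}$, and let $U$ be the union of the components of $G\setminus\{u\}$ that meet $K$. We claim that every matched set $F$ is compatible with the resulting quadruple $(u,w,U,W)$. If $F$ meets $U$ and $W$, then it contains an edge from $u$ to $U$, and this edge lies in a block of $\mathcal K$. Since $F\not\subseteq K$, the set $F$ uses $B$. So $F\in\mathcal F$, and $u,w\in F$. The twist detaches $U$ from $u$ and attaches it at $w$. We say that it \emph{slides $C$ to $w$}. We can slide in $G'$ in the same way, provided that $B'$ and $C'$ meet.

\smallskip
\emph{Step 3: the graph $G$ has no cut vertex.}
Otherwise, let $\mathcal B$ be a minimal set of at least two blocks whose union is matched. A matched set uses either at most one block of $\mathcal B$ or all of them. To see this, intersect the union of $\mathcal B$ with the union of the blocks that the set uses.

Suppose that $|\mathcal B|\ge3$, and choose $C,D\in\mathcal B$ that meet in $G'$. They do not meet in $G$, by minimality. Let $B\in\mathcal B$ be the block that follows $C$ on the way from $C$ to $D$ in $G$, entered at $u$ and left at $w\neq u$. In the notation of Step 2, the matched set $K$ uses $C$ but not $B$, so it does not use $D$. For $F\in\mathcal F$, the union of $K$ and the blocks used by $F$ is matched and uses $B$ and $C$, so it uses $D$. Hence $F$ uses $D$, and $w\in F$. We can therefore slide $C$ to $w$, which reduces the number of blocks between $C$ and $D$. Repeating this, we make $C$ and $D$ meet in $G$. Then $C\cup D$ is a new matched set, a contradiction.

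So $\mathcal B=\{B,C\}$, and these blocks meet at some $u$ in $G$ and at some $u'$ in $G'$. We claim that, after sliding $C$, some edge $e$ of $B$ contains the common vertex of the two blocks both in $G$ and in $G'$. The sets $F\cap B$ with $F\in\mathcal F$ are matched and contain $u$, and their counterparts contain $u'$. If $|X|\ge2$, then $X$ is matched, so it contains an edge $e$. In each graph we slide $C$ to an endpoint of $e$.

If $X=\{u\}$, then among the intersections of the sets $F\cap B$ there are matched sets $F_1,F_2$ with $F_1\cap F_2=\{u\}$, and we have $u'\in F_1'\cap F_2'$. Let $\pi$ be a shortest path in $B\setminus\{u\}$ from $F_1$ to $F_2$, starting at $p\in F_1$, and let $H_\pi$ be the span of its edges. Then
$$H_{F_1}\cap(H_{F_2}+H_\pi)=\kk(u-p),\qquad H_{F_1}\cap H_\pi=0.$$
By \eqref{eq:chain}, the image of this line is spanned by a difference $a'-b'$, and a chain from $a'$ to $b'$ must use $F_2'$. So $u'$ is joined to $a'$ by a chain as well, which forces $u'\in\{a',b'\}$. Hence $e=\{u,p\}$ has the required property, and the claim is proved.

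Now exchange the roles of $B$ and $C$. The new slides move $B$ as a whole, so $e$ keeps its property. Renaming vertices, we obtain edges $\{u,p\}$ in $B$ and $\{u,q\}$ in $C$ that correspond to edges $\{u',p'\}$ and $\{u',q'\}$. The space $H$ is the direct sum of the subspaces of the blocks. Rescaling the summand $H_C$ preserves the subspaces of all matched sets, because they are spanned by edges. A suitable rescaling makes $\{p,q\}$ a new matched pair, a contradiction.

\smallskip
\emph{Step 4: conclusion.}
No matched set $E$ has a cut vertex $u$. Otherwise, by Step 3, there is a path $\pi$ in $G$ with interior outside $E$ whose endpoints $x,y$ lie in different components of $E\setminus\{u\}$. Then $H_E\cap H_\pi=\kk(x-y)$, and \eqref{eq:chain} applied in $V'$ shows that $\{x,y\}$ is an edge of $G$. This is absurd.

It follows that every Whitney twist of $G$ is compatible with all matched sets, and this remains true after the twist. By Whitney's theorem we may assume that the bijection of edges is induced by an isomorphism $G\to G'$; this is automatic if $|V|=2$. Each $E_i$ is the union of the edges that it contains, so it is sent to $E_i'$.
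\end{proof}

\section{The isomorphism problem and the RAAG recognition problem}\label{sec:final}

\subsection{The isomorphism problem}
For a biconnected graph $\Gamma$, let $\mathcal H(\Gamma)$ be the hypergraph that lists the maximal cliques and the minimal separators of $\Gamma$, each labelled by its type.

\begin{lemma}\label{lem:hyper to graph}
A twist of $\mathcal H(\Gamma)$ produces $\mathcal H(\Lambda)$, with the same types, for a biconnected graph $\Lambda$ that is twist equivalent to $\Gamma$.
\end{lemma}
\begin{proof}
Let $\tau=(u,w,U,W)$ be the twist. If $U$ or $W$ is empty, then $\tau$ only relabels vertices, so assume that neither is empty.

Suppose that $u$ and $w$ are not adjacent. Then no maximal clique meets both $U$ and $W$, so there are no edges from $U$ to $W$. Since $\Gamma$ is biconnected, there is a path from $u$ to $w$ with interior in $U$ and another with interior in $W$. A minimal separator that separates $u$ from $w$ therefore meets $U$ and $W$ and contains neither $u$ nor $w$. This contradicts compatibility.

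So $u$ and $w$ are adjacent. By Lemma~\ref{lem:cliques twist}, $\tau$ is a twist of $\Gamma$, and the maximal cliques of $\Lambda=\Gamma^\tau$ are the sets $K^\tau$. By Proposition~\ref{prop:twist}, the map $\tau_*$ extends to an isomorphism $\bb_\Gamma\to\bb_\Lambda$. Hence $\Lambda$ is biconnected by Proposition~\ref{prop:blocks}. Its minimal separators are the sets $S^\tau$, by Proposition~\ref{prop:separators} and \eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
The implication (1)$\Rightarrow$(2) is Proposition~\ref{prop:twist}, and (2)$\Rightarrow$(3) is clear. For a finitely generated group $G$, the graded Lie ring of the pro-$p$ completion is $\gr(G)\otimes\zz_p$. So (3) implies (4) with $\kk=\qq_p$.

Assume (4). The case of a single vertex is trivial. By Proposition~\ref{prop:blocks} and Lemma~\ref{lem:wedge}, we may assume that $\Gamma$ and $\Gamma'$ are biconnected. By Theorem~\ref{thm:arrangement}, the hypergraphs $\mathcal H(\Gamma)$ and $\mathcal H(\Gamma')$ satisfy the hypothesis of Proposition~\ref{prop:VW}, with an indexing that respects types. Apply Lemma~\ref{lem:hyper to graph} to each twist given by that proposition. We obtain a graph $\Lambda$ twist equivalent to $\Gamma$, and a bijection $V(\Lambda)\to V'$ that matches the maximal cliques. This bijection is a graph isomorphism.
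\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
The graph $\Gamma'$ is connected, because $\bbg{\Gamma'}$ is finitely generated. Let $(u,w,U,W)$ be a twist of $\Gamma$. An edge from $U$ to $W$ would span a $K_4$ with $u$ and $w$, so there is none. Since $\{u,w\}$ does not separate, $U$ or $W$ is empty, and the twisted graph is isomorphic to $\Gamma$. Now apply Theorem~\ref{thm:iso}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fp}]
One direction is Theorem~\ref{thm:arrangement}. For the other, apply Proposition~\ref{prop:VW} to the hypergraphs of maximal cliques. Consider a twist with $U$ and $W$ non-empty. If $u$ and $w$ were not adjacent, then $\flag\Gamma$ would be the union of two connected subcomplexes meeting in the two points $u$ and $w$, and it would not be simply connected. So we have a twist of $\Gamma$, by Lemma~\ref{lem:cliques twist}. The twisted graph has the same BBG, so it is again biconnected with simply connected flag complex, and we can continue.
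\end{proof}

\begin{remark}\label{rem:disconnected}
If $\Gamma$ has components $\Gamma_1,\dots,\Gamma_m$ with $m\ge2$, then Bass--Serre theory gives $\bbg\Gamma\cong\bbg{\Gamma_1}*\dots*\bbg{\Gamma_m}*F_\infty$, where $F_\infty$ is free of countably infinite rank. Each $\bbg{\Gamma_i}$ is the free product of the BBGs of its blocks, and the BBG of a biconnected graph is non-cyclic and freely indecomposable \cite[\S1.3]{Lei26}. By Kurosh's theorem and Theorem~\ref{thm:iso}, two disconnected graphs therefore define isomorphic BBGs if and only if their biconnected blocks can be paired off into twist equivalent pairs.
\end{remark}

\subsection{The RAAG recognition problem}

\begin{lemma}\label{lem:tree}
Suppose that $H$ has a basis $\mathcal E$ such that, for every maximal clique $K$, the subspace $H_K$ is spanned by a subset of $\mathcal E$. Then $\Gamma$ has a spanning tree $T$ in which every maximal clique spans a subtree. In particular, $T$ is a tree clique-spanner.
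\end{lemma}
\begin{proof}
Let $\mathcal K$ be the family of intersections of one or more maximal cliques. For $K\in\mathcal K$, the subspace $H_K$ is spanned by a subset of $\mathcal E$. So is $N_K=\sum H_J$, where the sum is over $J\in\mathcal K$ with $J\subsetneq K$. Every element of $\mathcal E$ lies in $H_K$ for a unique smallest $K\in\mathcal K$, so
$$\sum_{K\in\mathcal K}\dim(H_K/N_K)=\dim H=|V|-1.$$
For each $K$, choose a set $T_K$ of edges of $K$ that gives a basis of $H_K/N_K$, and let $T=\bigcup_KT_K$. By induction on $|K|$, the edges of $T$ that lie in $K$ span $H_K$, that is, they connect $K$. Hence $T$ is a connected spanning subgraph with at most $|V|-1$ edges, and so it is a tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:raag}]
The case of a single vertex is trivial. The implication (1)$\Rightarrow$(3) is \cite[Theorem 1.6]{CR26b}, and we recall an argument for it. Orient the edges of a tree clique-spanner $T$. Let $A$ be the RAAG generated by these edges, in which two edges commute if they lie in a common clique. Sending the edge $xy$ to $d_{xy}$ defines a homomorphism $A\to\bbg\Gamma$. Fix a root of $T$, and let $q_n(x)\in A$ be the product of the $n$-th powers of the oriented edges along the path from $x$ to the root. For adjacent $x$ and $y$, the edges on the path in $T$ from $x$ to $y$ commute in $A$. So Lemma~\ref{lem:DL} applies, and it gives the inverse homomorphism.

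The implications (3)$\Rightarrow$(4) and (3)$\Rightarrow$(5) are clear. For (4)$\Rightarrow$(3), recall that two elements of a RAAG either commute or freely generate a free group \cite{Bau81}. Two standard generators of an Artin group with label $3\le m<\infty$ satisfy a non-trivial relation, and their images in the Coxeter group do not commute. So an Artin group that embeds in $\raag\Gamma$ is right-angled.

Since $\raag\Lambda$ is the BBG of the cone over $\Lambda$, the implication (5)$\Rightarrow$(2) follows from Theorem~\ref{thm:iso}.

Finally, we prove (2)$\Rightarrow$(1). In a cone with apex $c$, every maximal clique contains $c$, so the vectors $x-c$ with $x\neq c$ form a basis as in Lemma~\ref{lem:tree}. By \eqref{eq:tau} and Lemma~\ref{lem:cliques twist}, the existence of such a basis is preserved by twists. Hence Lemma~\ref{lem:tree} applies to $\Gamma$.
\end{proof}

\begin{example}[No redundant triangles]
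Let $n\ge4$. Take a complete graph on vertices $x_i$, $i\in\zz/n$, and add vertices $y_i$ adjacent only to $x_i$ and $x_{i+1}$. The flag complex of the resulting graph $\Gamma$ is contractible. The minimal separators are the edges $x_ix_{i+1}$, and no three of them form a triangle, so the obstruction of \cite[Theorem E]{CR26a} does not apply. If $\bbg\Gamma$ were a RAAG, then the proof of Theorem~\ref{thm:raag} would give a spanning tree in which every maximal clique spans a subtree. Each edge $x_ix_{i+1}$ is the intersection of two maximal cliques, so this tree would contain a cycle. Hence $\bbg\Gamma$ is not an Artin group.
\end{example}

\end{document}
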